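\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmzero}{Theorem 0}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Piic}{\mathbb P_{\mathsf{IIC}}}
\newcommand{\Eiic}{\mathbb E_{\mathsf{IIC}}}
\newcommand{\Ps}{\mathsf P^\star}
\newcommand{\Es}{\mathsf E^\star}
\newcommand{\Cl}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Reff}{R_{\rm eff}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\ug}{\underline g}
\newcommand{\og}{\overline g}
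\newcommand{\off}{\text{ off }}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title{Random walk on the IIC under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long random walk on the incipient infinite cluster (IIC) of $\Z^d$ takes to leave a Euclidean ball of radius $r$, for finite-range and long-range percolation. We assume only that the critical triangle diagram is finite. We prove that the IIC exists, that the exit time has the order of $\pi(r)^{-3}$, where $\pi(r)$ is the one-arm probability, and that $\pi(r)=r^{-(4\wedge\alpha)/2+o(1)}$, where $\alpha\in(0,\infty]$ is the decay exponent of the edges. The exit time has the exact order $r^{3(4\wedge\alpha)/2}$ whenever $\alpha<4$, and for every model studied by Heydenreich, van der Hofstad and Hulshof. It also follows that the triangle diagram of finite-range percolation diverges when $d\le5$.
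\end{abstract}
\maketitle

\section{Introduction and main results}

The \emph{incipient infinite cluster} (IIC) is the random graph that one sees from a typical vertex of a very large critical percolation cluster. This paper is about the time that simple random walk on the IIC needs to travel a given distance.

There are two natural distances, and so there are two kinds of balls. Writing $d_\omega$ for the graph distance in a percolation configuration $\omega$, they are
\[
Q_r(x)=\{y\in\Z^d:|y-x|\le r\}\qquad\text{and}\qquad B_n(x)=\{y\in\Z^d:d_\omega(x,y)\le n\}.
\]
We call them \emph{extrinsic} and \emph{intrinsic}, and we omit $x$ when $x=0$.

Kozma and Nachmias \cite{KN09} showed that in high dimensions the exit time $\tau_{B_n}$ is of order $n^3$. Heydenreich, van der Hofstad and Hulshof \cite{HHH} took up the extrinsic problem in the regime of the lace expansion, where the triangle diagram is close to $1$. They proved that $\tau_{Q_r}$ has exponent $6$ for finite-range models. For long-range models with decay exponent $\alpha$ they proved an upper bound of order $r^{3(4\wedge\alpha)/2}$ in probability. They obtained a matching lower bound only under two further assumptions, one on the one-arm probability and one on the scaling limit of the backbone. The first of these fails when $\alpha<4$.

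\subsubsection*{Our contribution} We complete the main theorem of \cite{HHH} and remove its perturbative hypothesis.
\begin{enumerate}
\item We show that the exit time exponent equals $3(4\wedge\alpha)/2$ for every $\alpha$, including $\alpha=2$ and $\alpha=4$.
\item We find the exit time up to constant factors, without the two further assumptions.
\item We require the triangle diagram to be finite, but not to be close to $1$. Under this condition alone we construct the IIC and compute the one-arm exponent.
\end{enumerate}

The following theorem collects the exponents. In it, $p_n$ is the heat kernel of the walk, $W_n$ is its range after $n$ steps, and $\alpha=\infty$ for finite-range models. The models are defined in Section \ref{s:models}.

\begin{thmzero}
Consider a finite-range or long-range percolation model on $\Z^d$ that satisfies the triangle condition. Then the IIC-measure $\Piic$ exists. For $\Piic$-almost every $\omega$ and almost every trajectory of the walk,
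\begin{equation}\label{e:int0}
\lim_{n\to\infty}\frac{\log p_{2n}(0,0)}{\log n}=-\frac23,\qquad
\lim_{n\to\infty}\frac{\log|W_n|}{\log n}=\frac23,\qquad
\lim_{n\to\infty}\frac{\log E^0_\omega\tau_{B_n}}{\log n}=3,
\end{equation}
and
\begin{equation}\label{e:ext0}
\lim_{r\to\infty}\frac{\log E^0_\omega\tau_{Q_r}}{\log r}
=\lim_{r\to\infty}\frac{\log\tau_{Q_r}}{\log r}=\frac{3(4\wedge\alpha)}2.
\end{equation}
\end{thmzero}

\subsection{High-dimensional percolation}\label{s:models}

\subsubsection*{Percolation models}
Let $D$ be a probability distribution on $\Z^d\setminus\{0\}$ that is invariant under permutations and sign changes of the coordinates. An \emph{edge} is a pair $\{x,y\}$ with $D(y-x)>0$. Under $\P_p$ the edges are independently open with probabilities $pD(y-x)$, where $0\le p\le\|D\|_\infty^{-1}$. We consider two classes of models.
\begin{itemize}
\item \emph{Finite-range:} $D$ has finite support, which contains the unit vectors. We set $\alpha=\infty$.
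\item \emph{Long-range:} $D(x)\asymp|x|^{-d-\alpha}$ for some $\alpha\in(0,\infty)$.
\end{itemize}
Here $\asymp$ means that the ratio is bounded above and below by positive constants. Let $p_c$ be the critical point and $\Cl$ the cluster of the origin. We write $\P=\P_{p_c}$ and
\[
G(x)=\P(0\conn x),\qquad \chi(p)=\E_p|\Cl|,\qquad \pi(r)=\P(0\conn Q_r^c).
\]

\subsubsection*{The triangle condition}
Let $\triangle=G*G*G$. The \emph{triangle condition} is that $\triangle(0)<\infty$. \textbf{We assume it from now on.} It forces $p_c<\|D\|_\infty^{-1}$.

The condition is known for nearest-neighbor percolation with $d\ge11$ \cite{FH17}, and for sufficiently spread-out models with $d>3(2\wedge\alpha)$ \cite{HS90,HHS08}. By the two-point function estimates of \cite{Hut25b}, it also holds for regular power-law kernels with $\alpha<2\wedge(d/3)$ that are not spread out.

\subsubsection*{The IIC-measure}
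As in \cite{HJ04,HHHa}, we obtain the IIC by letting $p\uparrow p_c$ in
\[
\Q_p(F)=\frac1{\chi(p)}\sum_{x\in\Z^d}\P_p(F\cap\{0\conn x\}).
\]

\subsubsection*{Random walk}
Let $\mu_x$ be the number of open edges at $x$. We write $P^x_\omega$ and $E^x_\omega$ for the law and the expectation of simple random walk $(X_n)$ on $\omega$ started at $x$. We set $p_n(x,y)=P^x_\omega(X_n=y)/\mu_y$ and $\tau_S=\inf\{n:X_n\notin S\}$. The annealed law is $\Ps=\int P^0_\omega\,\Piic({\rm d}\omega)$, with expectation $\Es$.

\subsection{Main results}

\begin{theorem}[Existence of the IIC]\label{t:iic}
The limit $\Piic(F)=\lim_{p\uparrow p_c}\Q_p(F)$ exists for every cylinder event $F$. It defines a probability measure under which $\Cl$ is almost surely infinite and locally finite.
\end{theorem}

\begin{theorem}[Exit times from extrinsic balls]\label{t:exit}
For $r\ge1$,
\[
\Es\tau_{Q_r}\asymp\pi(r)^{-3}.
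\]
Moreover, there are $C,c>0$ such that for all $r,\lambda\ge1$,
\begin{align*}
\Ps\big(\lambda^{-1}\le\pi(r)^3\,\tau_{Q_r}\le\lambda\big)&\ge1-C\lambda^{-c},\\
\Piic\big(\lambda^{-1}\le\pi(r)^3\,E^0_\omega\tau_{Q_r}\le\lambda\big)&\ge1-C\lambda^{-c}.
\end{align*}
\end{theorem}

\begin{theorem}[The one-arm probability]\label{t:arm}\leavevmode
\begin{itemize}
\item[(a)] If $\alpha<4$, then $\pi(r)\asymp r^{-\alpha/2}$.
\item[(b)] If $4\le\alpha\le\infty$, then $\pi(r)=r^{-2+o(1)}$.
\item[(c)] If $4\le\alpha\le\infty$, and there are $C,c>0$ such that for all $r\ge1$
\begin{equation}\label{e:H}
\sum_{x\in Q_r}G(x)\ge cr^2\qquad\text{and}\qquad\sum_{x\in Q_r}(G*G)(x)\le Cr^4,
\end{equation}
then $\pi(r)\asymp r^{-2}$.
\end{itemize}
\end{theorem}

The bounds \eqref{e:H} hold for all the models of \cite{HHH} with $\alpha>2$. The first is part of \cite[Theorem 1.5]{HHHa}, and the second follows from the infrared bound \cite{HS90,HHS08}. Hence
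\[
\Es\tau_{Q_r}\asymp r^{3(4\wedge\alpha)/2}
\]
for every model of \cite{HHH}. Part (b) also has a consequence for low dimensions.

\begin{cor}[Divergence of the triangle diagram]\label{c:dim}
No finite-range model with $d\le5$ satisfies the triangle condition.
\end{cor}

We do not know whether \eqref{e:H} can be omitted from (c). If it can, then the proof of the corollary also rules out $d=6$.

\subsection{Discussion}

\subsubsection*{Literature}
Random walk on the IIC was first studied rigorously by Kesten \cite{Kes86}. The route from volume and resistance estimates to \eqref{e:int0} is due to Barlow, J\'arai, Kumagai and Slade \cite{BJKS} and to Kumagai and Misumi \cite{KM08}. Once the IIC has been constructed, our proof of \eqref{e:int0} is essentially that of \cite{KN09,HHH}. The high-dimensional IIC was constructed with the lace expansion in \cite{HJ04,HHHa}, and from pointwise two-point function estimates in \cite{CCHS}.

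Assuming pointwise estimates on $G$, Kozma and Nachmias \cite{KN11} proved that $\pi(r)\asymp r^{-2}$ for finite-range models. Under the corresponding assumption, Hulshof \cite{Hul15} proved that $\pi(r)\asymp r^{-(4\wedge\alpha)/2}$ for $\alpha\neq2$. A remark in \cite{Hul15} anticipates a logarithmic correction at $\alpha=2$. Theorem \ref{t:arm}(a) shows that there is none.

Far more is now known for finite-range models under inputs supplied by the lace expansion. Blanc-Renaudie and Hutchcroft \cite{BH26} found the scaling limit of large clusters and the asymptotics of $\pi(r)$; see also \cite{CCFK}. Cabezas, Croydon and Fribergh \cite{CCF} found the scaling limit of the walk. Our results add nothing in that setting. They are aimed at long-range models, and at models for which only the triangle condition is assumed. That all exponents, the spatial ones included, cannot take their mean-field values when $d<6$ is classical \cite{CC87,Tas87}. Corollary \ref{c:dim} needs no assumption on spatial exponents.

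Two recent works are close in spirit to Sections \ref{s:renewal} and \ref{s:scale}. Hutchcroft \cite{Hut25a} analyses long-range percolation without a small parameter, using that the clusters at the two ends of a long pivotal edge are almost independent. We borrow this idea. Blanc-Renaudie \cite{BR26} develops a Markovian renormalisation for high-dimensional percolation. It also dispenses with a small triangle diagram, and it gives much finer information on the two-point function. For finite-range models with $d>6$ its conclusions may overlap with those of these two sections. We do not use it.

\subsubsection*{Overview of the proofs}
The triangle condition gives $\triangle(v)\to0$ as $|v|\to\infty$, and $\triangle(v)$ is our small parameter. We cut the configuration at a sparse random set of \emph{rods}, whose ends differ by $\pm v$. A rod is a long edge in a long-range model, and a long path without side branches in a finite-range model. This is a diminishment in the sense of Aizenman and Grimmett \cite{AG91}.

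The BK-inequality bounds a long connection by a random walk whose steps are the pieces between the cuts. In Section \ref{s:renewal} we show that the total mass of a step is at most $1+o(1)$. This gives Theorem \ref{t:iic}. It also lets us move up in scale by an arbitrarily large factor $N$ at the cost of a constant that does not depend on $N$. Iterating this in Section \ref{s:scale} proves the main technical result, Theorem \ref{t:scale}. Section \ref{s:int} treats the intrinsic geometry, Section \ref{s:ext} the extrinsic geometry, and Section \ref{s:walk} the walk.

\section{Definitions, known results and the main technical theorem}

The constants $C,c>0$ may change from line to line. All paths are finite and self-avoiding. We write $\P^\ell$ for the law of critical percolation with all edges longer than $\ell$ closed, and we set
\[
\sigma_q(\ell)=\sum_{|x|\le\ell}|x|^qD(x).
\]

Let $\partial B_n=B_n\setminus B_{n-1}$, and let $\F_n$ be the $\sigma$-field generated by $B_{n-1}$ and the states of the edges that touch it. Given $\F_n$, the other edges have their original law. Every vertex of $\partial B_{n+j}$ lies at distance exactly $j$ from some vertex of $\partial B_n$ in the graph with $B_{n-1}$ deleted. We refer to these two facts as the \emph{Markov property}.

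\begin{theorem}[Consequences of the triangle condition \cite{AN84,BA91,Hut22}]\label{t:known}
We have $\chi(p)\asymp(p_c-p)^{-1}$ for $p<p_c$, and $\P(|\Cl|\ge n)\le Cn^{-1/2}$. Moreover, $\triangle(x)\le\triangle(0)$ for all $x$, and $\triangle(x)\to0$ as $|x|\to\infty$.
\end{theorem}

In particular,
\begin{equation}\label{e:dthird}
\Big(\sum_{x\in Q_r}G(x)\Big)^3\le\sum_{x\in Q_{3r}}\triangle(x)=o(r^d).
\end{equation}

We use two classical inequalities for i.i.d.\ symmetric real random variables $Y,Y_1,Y_2,\dots$. The first is due to Esseen \cite{Ess68} and the second to Rosenthal \cite{Ros70}. With an absolute constant $C$,
\begin{align}
\sup_{y}P(|Y_1+\dots+Y_j-y|\le r)&\le C\big(j\,E[(Y/r)^2\wedge1]\big)^{-1/2},\label{e:esseen}\\
E(Y_1+\dots+Y_j)^8&\le C\big(j\,EY^8+(j\,EY^2)^4\big).\label{e:rosenthal}
\end{align}

Let $\Gamma(n)$ be the supremum of the probability that $\partial B_n\ne\emptyset$, over all measures obtained from $\P$ by closing a deterministic set of edges. The next lemma is essentially contained in \cite{AN84,KN09,Sap10}. We include the short proof because degrees may be unbounded.

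\begin{lemma}[Intrinsic balls at criticality]\label{l:balls}
For all integers $n,k,q\ge1$,
\[
n\le\E|B_n|\le Cn,\qquad\Gamma(n)\le\frac Cn,\qquad
\E\Big[\Big(\sum_{x\in B_n}(1+\mu_x)^q\Big)^k\Big]\le C_{k,q}\,n^{2k-1}.
\]
\end{lemma}

\begin{proof}
Thinning gives $\E|B_n|\le(p_c/p)^n\chi(p)$. Take $p=p_c(1-\frac1{2n})$ for the upper bound. The Markov property gives $\chi(p)\le\E_p|B_{j-1}|+\chi(p)\E_p|\partial B_j|$. Sum over $1\le j\le n$, divide by $\chi(p)$ and let $p\uparrow p_c$ for the lower bound.

If $|\Cl|<\delta n^2$, then there is a first $j\in(n,2n]$ with $|\partial B_j|\le\delta n$. The Markov property at this level gives
\[
\Gamma(3n)\le C/(\sqrt\delta\,n)+\delta n\,\Gamma(n)^2.
\]
With $M$ large and $\delta=1/(6M)$, the bound $n\Gamma(n)\le M$ therefore passes from $n$ to $3n$. Since $\Gamma$ is non-increasing, the second claim follows.

Any $k$ vertices of $B_n$ are joined to $0$ by a tree made of $2k-1$ edge-disjoint paths of length at most $n$, some of them possibly trivial. So the BK-inequality gives $\E|B_n|^k\le C_k(\E|B_n|)^{2k-1}$. The event $F=\{x_1,\dots,x_k\in B_n\}$ has a witness with at most $2k$ edges at each vertex. Hence
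\[
\P\Big(F,\ \sum_i\mu_{x_i}\ge j+2k^2\Big)\le\P(F)\,\P\Big(\sum_i\mu_{x_i}\ge j\Big).
\]
Degrees have exponential moments, so the third claim follows.
\end{proof}

Our main technical theorem says that a single length $\xi(n)$ governs the positions of the vertices of $B_n$, apart from the effect of individual long edges.

\begin{theorem}[The spatial scale of an intrinsic ball]\label{t:scale}
For every $\eps\in(0,\frac16]$ there are a non-decreasing function $\xi:\mathbb N\to[1,\infty)$ and a constant $C$ such that for all $n\ge1$:
\begin{itemize}
\item[(a)] $\xi(n)\ge C^{-1}(n/k)^{1/2-\eps}\xi(k)$ for $1\le k\le n$, and $\xi(n)\le Cn^{1/(2\wedge\alpha)+\eps}$;
\item[(b)] $\E|B_k\cap Q_{\xi(n)}|\le\eps k$ for all $k\ge Cn$;
\item[(c)] $\E^\ell\sum_{x\in B_{4n}}|x|^8\le Cn\big(\xi(n)^8+n^{3/2}\sigma_8(\ell)\big)$ for all $\ell\ge C$.
\end{itemize}
\end{theorem}

\section{The renewal inequality and the proof of Theorem \ref{t:iic}}\label{s:renewal}

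\subsection{Rods}
For each large integer $m$ we define a path $\gamma$ from $0$ to a vertex $v$, with $|v|\to\infty$ as $m\to\infty$. In a long-range model, $\gamma$ is the single edge from $0$ to $v=me_1$.

In a finite-range model, let $R$ be the greatest length of an edge. Then $\sum_{x\in Q_{Rn}}G(x)\ge\E|B_n|\ge n$, so \eqref{e:dthird} shows that $d\ge4$. Let $w$ be a uniformly chosen unit vector in the positive orthant of the span of $e_2,e_3,e_4$. Consider the tube
\[
\mathcal T=\{x\in\Z^d:\operatorname{dist}(x,\R w)\le R+6\}.
\]
The probability that $x\in\mathcal T$ is at most $C(1+|x|)^{-2}$, and it vanishes unless $x$ is within distance $R+6$ of this three-dimensional span. It is therefore square summable in $x$. So is $G$. By the Cauchy--Schwarz inequality, for almost every $w$,
\begin{equation}\label{e:tube}
\sum_{x\in\mathcal T}G(x)<\infty.
\end{equation}
Fix such a $w$ whose three non-zero coordinates are rationally independent. Let $\gamma$ consist of the first $m$ steps of the nearest-neighbor path $t\mapsto\lfloor tw\rfloor$, followed by the same steps in reverse order. Then $\gamma$ lies in the hyperplane $\{x_1=0\}$, within distance $6$ of $\R w$.

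In both cases $v-\gamma=\gamma$ as unoriented paths.

\begin{defn}[Rods and $s$-open paths]
A \emph{rod} $g$ is a translate of $\gamma$. Let $E(g)$ consist of the edges of $g$ and all edges that touch an inner vertex of $g$. The rod is \emph{bare} if its own edges are open and the other edges of $E(g)$ are closed. Let $b=b(p)>0$ be the probability of this event.

Give the rods independent uniform labels $U_g\in[0,1]$, and call $g$ \emph{$s$-marked} if $U_g\le s$. A path is \emph{$s$-open} if it is open and contains no rod that is both bare and $s$-marked. We write $x\conn_sy$ if there is an $s$-open path from $x$ to $y$. An event occurs \emph{off $g$} if it occurs after all edges of $E(g)$ have been closed.
\end{defn}

In this section and the next, $A$ denotes a constant that does \emph{not} depend on $m$, while $C_\gamma$ may depend on $m$. Both may change from line to line. We take $p\in[p_c/2,p_c]$. We write $\theta=(1-s)^{-C_\gamma}$, with $C_\gamma$ large enough for each use below, and we take $s$ so small that $\theta\le2$.

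An $s$-open path $\zeta$ has a \emph{certificate}. It consists of the edges of $\zeta$ and, for each rod $g\subset\zeta$, either the label $U_g>s$ or an open edge of $E(g)\setminus g$. Such an \emph{extra edge} touches an inner vertex of $\zeta$, so it is not used by any path containing $\zeta$.

Certificates show that $\{x\conn_sy\}$ is increasing in the edges and in the labels. No event below involves more than two thresholds $t<s$. A label can then be replaced by two independent bits, with $U_g>t$ if the first bit is $1$ and $U_g>s$ if both are. So the Harris and BK-inequalities apply.

\begin{lemma}[Disjoint certificates]\label{l:cert}
Let $\zeta$ be a shortest $t$-open path between its ends. Then certificates of edge-disjoint subpaths of $\zeta$, for any thresholds, are disjoint.
\end{lemma}

\begin{proof}
Only an extra edge can be shared, so we may assume that the model has finite range. A shared extra edge is an open edge outside $\zeta$ that joins two inner vertices $y,y'$ of $\zeta$. It gives a shorter path. Any rod through this edge has $y$ or $y'$ as an inner vertex, and both have degree at least $3$, so the rod is not bare. Hence the shorter path is $t$-open, a contradiction.
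\end{proof}

Sums over rods will run over \emph{oriented} rods $g$, with bottom $\ug$ and top $\og=\ug\pm v$. The two orientations of a rod share a label. Define
\begin{gather*}
T_s(x)=\P_p(0\conn_sx),\qquad H_s(g,x)=\P_p(\og\conn_sx\off g),\\
K_s(g,g')=\P_p(\og\conn_s\ug'\off g\text{ and }g'),\\
\chi_s=\sum_xT_s(x),\qquad\kappa_s=\sum_{g'}K_s(g,g'),\qquad h_p=\frac1{\chi(p)}\sum_xH_0(g,x).
\end{gather*}
Translations and the map $x\mapsto-x$ act transitively on oriented rods, so $\kappa_s$ and $h_p$ do not depend on $g$. Note that $\kappa_s\le2\chi_s$ and $h_p\le1$.

\subsection{Three estimates}

\begin{lemma}[A path can avoid the rods at its ends]\label{l:ends}
For every $\eta>0$ there is a constant $A_\eta$ such that the following holds for all large $m$ and all $s\ge0$ that are small enough, depending on $m$ and $\eta$. If $\og=0$ and $S\subseteq\Z^d$, then
\[
\sum_{x\in S}T_s(x)\le A_\eta\sum_{g':\,\ug'\in S}K_s(g,g')+\eta\chi_s+C_{\gamma,\eta}.
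\]
In a long-range model, moreover, $\kappa_s\ge2(1-2p_cD(v))\chi_s$ whenever $\chi_s<\infty$.
\end{lemma}

\begin{proof}
Write $x=\ug'$. In a long-range model, a path from $0$ to $x$ can use $g$ only as its first edge and $g'$ only as its last. Hence
\[
T_s(x)\le K_s(g,g')+p_cD(v)\big(T_s(x-\ug)+T_s(\og')\big).
\]
Summing over $g'$ gives both claims.

Now let the model have finite range, and write $\Lambda_L=[-L,L]^d\cap\Z^d$. By \eqref{e:tube} we can choose an integer $L>R$, independent of $m$, such that $Z=\mathcal T\setminus\Lambda_{L-R}$ satisfies $\sum_{z\in Z}G(z)\le\eta/2$. Let $F_x$ be the event that some $s$-open path from $0$ to $x$ avoids $Z\cup(x+Z)$. By the BK-inequality,
\begin{equation}\label{e:Fx}
\sum_x\big(T_s(x)-\P_p(F_x)\big)\le\sum_x\sum_{z\in Z}G(z)\big(T_s(x-z)+T_s(x+z)\big)\le\eta\chi_s.
\end{equation}

For all but $C_{\gamma,\eta}$ values of $x$, the sets $\Lambda_L\cup g$ and $(x+\Lambda_L)\cup g'$ are more than $R$ apart. Fix such an $x$. On $F_x$, take the part $\zeta$ of the path from its last visit to $\Lambda_L$ until its next visit to $x+\Lambda_L$. It avoids $\Lambda_{L-R}$ and $x+\Lambda_{L-R}$, so it avoids $\mathcal T$ and $x+\mathcal T$. Since $g=\pm\gamma$ and $g'=x\pm\gamma$ as unoriented paths, no edge touching $\zeta$ lies in $E(g)\cup E(g')$. Thus $\zeta$ is $s$-open off $g$ and $g'$.

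Let $O$ be the event that all nearest-neighbor edges within the two cubes are open and that no rod meeting either cube is $s$-marked. This event is increasing, and $\P_p(O)\ge1/A_\eta$ for small $s$. Each cube remains connected when the inner vertices of its rod are deleted, because these lie in a coordinate hyperplane through the center and do not include the center. So on $F_x\cap O$ we can extend $\zeta$ within the cubes to a path from $0$ to $x$ that is $s$-open off $g$ and $g'$. The Harris inequality gives $K_s(g,g')\ge\P_p(F_x)/A_\eta$. Together with \eqref{e:Fx}, this proves the lemma.
\end{proof}

\begin{lemma}[Upper bounds from the first marked rod]\label{l:upper}
For $0\le t<s$,
\begin{align}
T_t(x)&\le T_s(x)+sb\sum_g\P_p(0\conn_s\ug\off g)\,H_t(g,x),\label{e:up1}\\
H_t(g,x)&\le\theta H_s(g,x)+\theta(s-t)b\sum_{g'}K_s(g,g')H_t(g',x).\label{e:up2}
\end{align}
The same inequalities hold for the quantities defined under $\P^\ell$, for $\ell\ge C_\gamma$.
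\end{lemma}

\begin{proof}
Suppose that $0\conn_tx$ occurs and $0\conn_sx$ does not. Take a shortest $t$-open path from $0$ to $x$, and let $g$ be the first bare $s$-marked rod on it. Then $U_g\in(t,s]$. The part of the path before $g$ is $s$-open, and the part after $g$ is $t$-open. Their certificates are disjoint by Lemma \ref{l:cert}. They contain no edge of $E(g)$, since $g$ is bare. Hence $\{0\conn_s\ug\}\circ\{\og\conn_tx\}$ occurs off $g$. This event is independent of $U_g$ and of the edges in $E(g)$. The BK-inequality now gives \eqref{e:up1}, even with $s-t$ in place of the factor $s$.

For \eqref{e:up2}, first intersect the event that defines $H_t(g,x)$ with the event that no rod $g'$ with $E(g')\cap E(g)\neq\emptyset$ is $s$-marked. By the Harris inequality this costs a factor of at most $\theta$. Every other rod is bare off $g$ with probability exactly $b$. So we can repeat the argument in the configuration off $g$, and then drop the restriction ``off $g$'' from the last factor.

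Closing the edges longer than $\ell$ affects nothing in this proof, provided that no edge of $E(\gamma)$ is longer than $\ell$.
\end{proof}

The opposite bound is a version of the argument of Aizenman and Newman \cite{AN84}.

\begin{lemma}[A lower bound from the first marked rod]\label{l:lower}
Let $p<p_c$, and let $\P'$ be $\P_p$ conditioned on an event $F$ that specifies the states of a finite set of edges $E_0$. Put $J=1$ if $F$ makes all these edges closed, and $J=1/\P_p(F)$ otherwise. Then
\[
\frac1{\chi(p)}\sum_x\P'(0\conn x)\ge\frac{sb}\theta\Big(h_p\sum_g\P'(0\conn_s\ug\off g)-2J\triangle(v)\chi_s-C_\gamma J|E_0|\Big).
\]
\end{lemma}

\begin{proof}
Let $S_0$ be the set of endpoints of the edges in $E_0$, and let $\Cl^g$ be the cluster of $0$ off $g$. For $g$ with $E(g)\cap E_0=\emptyset$, let $F_{g,x}$ be the event that
\begin{itemize}
\item[(i)] $g$ is bare and $s$-marked, and no other rod sharing an edge with $g$ is $s$-marked;
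\item[(ii)] $0\conn_s\ug$ off $g$;
\item[(iii)] $\og\conn x$ off $g$, by a path that avoids $\Cl^g\cup S_0$.
\end{itemize}
On $F_{g,x}$ we have $0\conn x$, and every open path from $0$ to $x$ runs through all of $g$, from $\ug$ to $\og$.

For fixed $x$ these events are disjoint. Indeed, suppose that $F_{g,x}$ and $F_{g',x}$ both occur with $g\ne g'$. Then the two rods lie on a common path from $0$ to $x$, and by (i) they share no edge. Say $g$ comes first. Then every open path from $0$ to $\ug'$ contains the bare $s$-marked rod $g$. This contradicts (ii) for $g'$.

By independence and the Harris inequality for the labels, $\P'(F_{g,x})$ is at least $sb/\theta$ times the probability that (ii) and (iii) both hold. Condition on the labels and on the edges touching $\Cl^g$. These determine (ii), and the edges available in (iii) still have law $\P_p$. By the BK-inequality, the conditional probabilities of (iii) sum over $x$ to at least
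\[
\chi(p)\Big(h_p-\sum_{z\in\Cl^g\cup S_0}G(z-\og)\Big).
\]

It remains to bound the subtracted terms. If (ii) holds and $z\in\Cl^g$, follow an open path from $z$ until it first meets an $s$-open path from $0$ to $\ug$, say at $y$. Then $\{0\conn_sy\}\circ\{y\conn\ug\}\circ\{y\conn z\}$ occurs. Therefore
\[
\sum_{g,z}\P'\big(\text{(ii)},\,z\in\Cl^g\big)G(z-\og)
\le J\sum_{g,y,z}T_s(y)G(\ug-y)G(z-y)G(z-\og)=2J\chi_s\triangle(v).
\]
The vertices of $S_0$ contribute at most $J\sum_g\sum_{z\in S_0}G(\ug)G(z-\og)\le4J|E_0|\triangle(0)$. Finally, we excluded at most $C_\gamma|E_0|$ rods.
\end{proof}

\begin{cor}[The mass of a step]\label{c:mass}
There is a constant $A$ with the following property. Given $\delta>0$, if $m$ is large enough and then $s>0$ is small enough, at $p=p_c$ we have
\[
sb\kappa_s\le1+\delta,\qquad\tfrac12\le sb\chi_s\le A,\qquad\chi_s\le A\kappa_s.
\]
\end{cor}

\begin{proof}
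Let $p<p_c$. Lemma \ref{l:ends} with $\eta=\frac12$ gives
\begin{equation}\label{e:chikappa}
\chi_s\le A\kappa_s+C_\gamma.
\end{equation}
Since $\chi_0=\chi(p)$ and $\kappa_0\le2h_p\chi(p)$, it follows that $h_p\ge1/A$ for $p$ close to $p_c$.

Fix $g$ with $\og=0$, and apply Lemma \ref{l:lower} to the event that all edges of $E(g)$ are closed. This gives
\[
h_p\ge\frac{sb}\theta\big(h_p\kappa_s-2\triangle(v)\chi_s-C_\gamma\big).
\]
Divide by $h_p$ and use \eqref{e:chikappa} to get
\[
(1-A\triangle(v))\,sb\kappa_s\le\theta+C_\gamma s.
\]
The events defining $\chi_s$ and $\kappa_s$ are increasing and have finite certificates. So this bound and \eqref{e:chikappa} extend to $p_c$ by monotone convergence. Since $\triangle(v)\to0$, they yield the upper bounds on $sb\kappa_s$ and $sb\chi_s$.

Summing \eqref{e:up1} with $t=0$ gives $\chi(p)\le\chi_s+2sb\chi_s\chi(p)$. Letting $p\uparrow p_c$ shows that $sb\chi_s\ge\frac12$. In particular, the term $C_\gamma$ in \eqref{e:chikappa} can be absorbed when $s$ is small.
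\end{proof}

\subsection{Existence of the IIC}

\begin{proof}[Proof of Theorem \ref{t:iic}]
Fix a finite set of edges $E_0$, and let $F_1,\dots,F_k$ be the events that specify its possible states. Put
\[
L_p(F)=sb\sum_g\P_p(F,\ 0\conn_s\ug\off g).
\]
For $m$ and $s$ as in Corollary \ref{c:mass}, $L_p(F_i)$ converges to the finite number $L_{p_c}(F_i)$ as $p\uparrow p_c$. Summing \eqref{e:up1} with $t=0$ gives $1\le\chi_s/\chi(p)+h_p\sum_iL_p(F_i)$. So $h=\liminf_{p\uparrow p_c}h_p$ satisfies
\[
h\sum_iL_{p_c}(F_i)\ge1.
\]
Multiplying Lemma \ref{l:lower} by $\P_p(F_i)$ gives
\[
\liminf_{p\uparrow p_c}\Q_p(F_i)\ge\theta^{-1}\big(hL_{p_c}(F_i)-2A\triangle(v)-C_\gamma|E_0|s\big).
\]
Sum over $i$, let $s\to0$, and then let $m\to\infty$. We obtain $\sum_i\liminf_{p\uparrow p_c}\Q_p(F_i)\ge1$. Since $\sum_i\Q_p(F_i)=1$, each $\Q_p(F_i)$ converges.

Kolmogorov's extension theorem now gives the measure $\Piic$. That $\Cl$ is infinite and locally finite is shown in Lemma \ref{l:compare}.
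\end{proof}

\subsection{The renewal inequality}
From now on $p=p_c$. We project on the first coordinate, and define measures on $\Z$ by
\[
f_s^\ell(k)=\frac1{\chi_s}\sum_{x:\,x_1=k}\P^\ell(0\conn_sx),\qquad f_s=f_s^\infty,\qquad u=\tfrac12(\delta_{v_1}+\delta_{-v_1}).
\]
They are symmetric, and $f_s$ is a probability measure.

\begin{prop}[Renewal inequality]\label{p:renewal}
There are constants $A$ and $(A_\eta)_{\eta>0}$ with the following property. Given $\eta>0$ and $N_0\ge2$, we can choose $m$ and $s_0>0$ such that for all $0<s\le s_0$ and $\ell\in[C_\gamma,\infty]$ there are symmetric measures $\nu_s^\ell\le\nu_s^\infty=\nu_s$ on $\Z$, with $\nu_s(\Z)=1$, that satisfy
\begin{equation}\label{e:nu}
\nu_s^\ell\le Af_s^\ell,\qquad\nu_s(S)\ge(f_s(S)-\eta)/A_\eta\quad\text{for all }S\subseteq\Z,
\end{equation}
and, for every $M\in[2,N_0]$,
\begin{equation}\label{e:renewal}
f_{s/M}^\ell\le\frac AM\Big(f_s^\ell+\sum_{j\ge0}\Big(1-\frac1{2M}\Big)^j\,f_s^\ell*f_s^\ell*u^{*(j+1)}*(\nu_s^\ell)^{*j}\Big).
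\end{equation}
\end{prop}

\begin{proof}
In a finite-range model, $u=\delta_0$ and $\ell$ plays no role. Put $\bar\kappa=\kappa_s$ and
\[
\nu_s(k)=\frac1{\kappa_s}\sum_{g':\,(\ug'-\og)_1=k}K_s(g,g').
\]
Reflection in $\{x_1=0\}$ fixes $\gamma$, so $\nu_s$ is symmetric. It therefore does not depend on the position or the orientation of $g$. The bounds \eqref{e:nu} follow from $K_s(g,g')\le T_s(\ug'-\og)$, Corollary \ref{c:mass}, and Lemma \ref{l:ends} with $\eta/2$.

In a long-range model, put $\bar\kappa=2\chi_s$ and $\nu_s^\ell=f_s^\ell$. Then \eqref{e:nu} is trivial.

In both cases, the image of $K_s(g,\cdot)$, defined under $\P^\ell$, under the map $g'\mapsto(\og'-\og)_1$ is at most $\bar\kappa\,\nu_s^\ell*u$. Let $t=s/M$. By Corollary \ref{c:mass} and the last claim of Lemma \ref{l:ends}, we can choose $m$ and $s_0$ such that
\[
\theta(s-t)b\bar\kappa=\theta\Big(1-\frac1M\Big)sb\bar\kappa\le1-\frac1{2M}\qquad\text{for all }M\in[2,N_0].
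\]
Now iterate \eqref{e:up2}. The remainder tends to zero because $H_t\le1$. Insert the resulting series in \eqref{e:up1}, drop the restriction ``off'' in the first and the last factor, and project. This gives
\[
\chi_tf_t^\ell\le\chi_sf_s^\ell+4sb\chi_s^2\sum_{j\ge0}\Big(1-\frac1{2M}\Big)^jf_s^\ell*u*(\nu_s^\ell*u)^{*j}*f_s^\ell.
\]
By Corollary \ref{c:mass}, $sb\chi_s\le A$ and $\chi_s/\chi_t\le2A/M$. This proves \eqref{e:renewal}.
\end{proof}

\section{The spatial scale: proof of Theorem \ref{t:scale}}\label{s:scale}

Fix $\eps\in(0,\frac16]$. In this section $A$ may depend on $\eps$, but not on $m$ or $N_0$. Let $\varrho(k)$ be the smallest integer $r$ such that $\E|B_k\cap Q_r|>\eps k$. It is finite by Lemma \ref{l:balls}, and it tends to infinity with $k$.

We will choose a large integer $N$, depending only on $\eps$ and the constants $A$, and use Proposition \ref{p:renewal} with $N_0=N^2$. Once $m$ has been fixed in this way, we only consider $k\ge k_0$, with $k_0$ large. In particular, $\varrho(k)\ge N|v|$.

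\subsubsection*{Comparison with intrinsic balls}
If $x\in B_k$ but $0\conn_sx$ fails, then a geodesic from $0$ to $x$ contains a bare $s$-marked rod. By the BK-inequality, for all $S\subseteq\Z^d$,
\[
\E|B_k\cap S|\le\sum_{x\in S}T_s(x)+2sb(\E|B_k|)^2.
\]
Put $s(k)=a/(bk)$. By Lemma \ref{l:balls} we can fix $a>0$, independent of $m$, so that for $s=s(k)$ the last term is at most $\eps k/(2d)$. By Corollary \ref{c:mass}, $\chi_{s(k)}\le Ak$.

By the definition of $\varrho(k)$ we have $\E|B_k\setminus Q_{\varrho(k)-1}|\ge k/2$. The law of $B_k$ is invariant under the symmetries of the lattice. So the expected number of $x\in B_k$ with $|x_1|\ge\varrho(k)/(2\sqrt d)$ is at least $k/(2d)$. Writing $S_k=\{j\in\Z:|j|\ge\varrho(k)/(2\sqrt d)\}$, we conclude that
\begin{equation}\label{e:quant}
f_{s(k)}\big([-\varrho(k),\varrho(k)]\big)\ge\frac1A,\qquad f_{s(k)}(S_k)\ge\frac1A,\qquad\nu_{s(k)}(S_k)\ge\frac1A.
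\end{equation}
For the third bound we used \eqref{e:nu}, with $\eta$ equal to half of the lower bound in the second.

\subsubsection*{The scale grows at least diffusively}
Let $\psi_s(r)=\sum_j\nu_s(j)\big((j/r)^2\wedge1\big)$. By \eqref{e:renewal} and \eqref{e:esseen},
\[
f_{s/M}([-r,r])\le\frac AM\Big(1+\sum_{j\ge1}\Big(1-\frac1{2M}\Big)^j(j\psi_s(r))^{-1/2}\Big)\le A\big(M\psi_s(r)\big)^{-1/2}.
\]
Let $k'$ be an integer with $M=k'/k\in[N,N^2]$. Take $s=s(k)$ and $r=\varrho(k')$. The first bound in \eqref{e:quant}, applied to $k'$, gives
\begin{equation}\label{e:psi}
M\psi_{s(k)}(\varrho(k'))\le A.
\end{equation}
The third bound in \eqref{e:quant} gives $\psi_{s(k)}(r)\ge A^{-1}\big((\varrho(k)/r)^2\wedge1\big)$. So if $N$ is large, then $\varrho(k')\ge\sqrt{M/A}\,\varrho(k)\ge M^{1/2-\eps}\varrho(k)$. By iteration,
\begin{equation}\label{e:growth}
\varrho(k')\ge(k'/k)^{1/2-\eps}\varrho(k)\qquad\text{for all }k'\ge Nk.
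\end{equation}

\subsubsection*{Moments}
Put $k_i=N^ik_0$, $s_i=s(k_i)$, $\varrho_i=\varrho(k_i)$ and $I_q^\ell(i)=\sum_j|j|^qf^\ell_{s_i}(j)$. We first show that
\begin{equation}\label{e:initial}
I_q^\ell(0)\le C\sigma_q(\ell)\qquad\text{for }0<q\le8.
\end{equation}
Let $s=s(k_0)$, and let $\zeta$ be a shortest $s$-open path from $0$ to $x$. Then
\[
|x|^q\le|\zeta|^8\sum_{e\in\zeta}|e|^q=\sum_{e_0,\dots,e_8\in\zeta}|e_0|^q,
\]
where $|\zeta|$ is the number of edges and $|e|$ is the Euclidean length. If $j$ of the nine edges are distinct, removing them leaves $j+1$ paths. These have disjoint certificates by Lemma \ref{l:cert}. By the BK-inequality, each pattern of orders and coincidences contributes at most $\chi_s^{j+1}p_c^j\sigma_q(\ell)$ to $\sum_x|x|^q\P^\ell(0\conn_sx)$. This proves \eqref{e:initial}.

Choose $0<\beta<2\wedge\alpha$ with $1/\beta<1/(2\wedge\alpha)+\eps$. The $\beta$th absolute moment is subadditive for independent symmetric variables, because $\frac12(|x+y|^\beta+|x-y|^\beta)\le|x|^\beta+|y|^\beta$. By \eqref{e:quant}, $|v|^\beta\le\varrho_i^\beta\le AI_\beta^\infty(i)$. So \eqref{e:renewal} gives $I_\beta^\infty(i+1)\le ANI_\beta^\infty(i)$. Since $\sigma_\beta(\infty)<\infty$, for large $N$ we get
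\begin{equation}\label{e:rhoupper}
\varrho_i\le C(AN)^{i/\beta}\le Ck_i^{1/(2\wedge\alpha)+\eps}.
\end{equation}

Next we bound the eighth moment by the quantile $\varrho_i$, in the manner of the Hoffmann-J\o rgensen inequality. Complete $f^\ell_{s_i}$ and $\nu^\ell_{s_i}$ to probability measures by adding mass at $0$. This only increases the right-hand side of \eqref{e:renewal}. Let $Y$ have the completed law $\nu^\ell_{s_i}$, and let $r=\varrho_{i+1}$. By H\"older's inequality and \eqref{e:psi},
\[
N\,EY^2\le Nr^2\psi_{s_i}(r)+(N\,EY^8)^{1/4}\big(N\,P(|Y|>r)\big)^{3/4}\le Ar^2+A(N\,EY^8)^{1/4}.
\]
Also $EY^8\le AI_8^\ell(i)$ by \eqref{e:nu}. Hence \eqref{e:renewal} and \eqref{e:rosenthal} give
\[
I_8^\ell(i+1)\le A\big(NI_8^\ell(i)+N^4|v|^8+(N\,EY^2)^4\big)\le A\varrho_{i+1}^8+ANI_8^\ell(i).
\]
Fix the constant $A$ in the last expression, and take $N\ge4A^2$. Then $AN\le N^{3/2}$, and \eqref{e:growth} gives $\varrho_{i+1}^8\ge N^{8/3}\varrho_i^8\ge2AN\varrho_i^8$. By induction from \eqref{e:initial},
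\begin{equation}\label{e:eighth}
I_8^\ell(i)\le2A\varrho_i^8+CN^{3i/2}\sigma_8(\ell).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:scale}]
Given $n$, let $i\ge0$ be the smallest integer with $s_i\le1/(8n)$, and put $\xi(n)=\varrho_i$. Then $k_i\asymp n$. Part (a) follows from \eqref{e:growth} and \eqref{e:rhoupper}. If $k\ge Nk_i$, then $\varrho(k)>\xi(n)$ by \eqref{e:growth}, which proves (b).

A path of length at most $4n$ contains at most $4n$ rods. With probability at least $\frac12$, none of them is $s_i$-marked. By the symmetry of $B_{4n}$,
\[
\E^\ell\sum_{x\in B_{4n}}|x|^8\le d^4\,\E^\ell\sum_{x\in B_{4n}}x_1^8\le2d^4\chi_{s_i}I_8^\ell(i).
\]
Since $\chi_{s_i}\le Cn$, part (c) follows from \eqref{e:eighth}.
\end{proof}

\section{Intrinsic distances for the IIC}\label{s:int}

The first two lemmas of this section follow \cite{KN09} and \cite[Section 6]{HHH}. In particular, the bound \eqref{e:sqrt} is from \cite{HHH}, and the cutsets in Lemma \ref{l:good} are the ``lanes'' of \cite{NP08,KN09}.

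\begin{lemma}[Comparison with critical percolation]\label{l:compare}
Under $\Piic$ the cluster $\Cl$ is infinite and locally finite. If $Y\ge0$ is $\F_n$-measurable and $F\in\F_n$, then
\begin{gather}
\Eiic Y\le\E\big[|\partial B_n|\,Y\big],\qquad\Eiic Y\le n^{-1}\E\big[|B_{2n}|\,Y\big],\label{e:compare}\\
\Piic(F)\le C\sqrt{n\P(F)}.\label{e:sqrt}
\end{gather}
\end{lemma}

\begin{proof}
If the edge $\{x,y\}$ is open, then $\Cl$ is contained in the union of the clusters of $0$, $x$ and $y$ with this edge removed. So $\Q_p(\{x,y\}\text{ is open})\le3p_cD(y-x)$, and the same holds under $\Piic$. In particular, degrees are finite.

Up to null sets, $\F_n$ therefore has countably many atoms $F$, each of which specifies the edges touching a finite set. By the bound just proved, such an event is approximated by cylinder events, uniformly in $p$. Hence $\Q_p(F)\to\Piic(F)$ and $\P_p(F)\to\P(F)$. By the Markov property,
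\[
\Q_p(F)\le\big(|B_{n-1}|/\chi(p)+|\partial B_n|\big)\P_p(F).
\]
Letting $p\uparrow p_c$ and summing over atoms proves the first bound. It shows that $\partial B_n\neq\emptyset$ almost surely under $\Piic$. Averaging the first bound over the radii in $(n,2n]$ gives the second. The Cauchy--Schwarz inequality and Lemma \ref{l:balls} give \eqref{e:sqrt}.
\end{proof}

Write $V_n(x)=\sum_{y\in B_n(x)}\mu_y$ and $V_n=V_n(0)$.

\begin{lemma}[Volume and effective resistance]\label{l:good}
For all integers $n,k,q\ge1$ and all $\lambda>0$,
\begin{gather}
\Eiic\Big[\Big(\sum_{x\in B_n}\mu_x^q\Big)^k\Big]\le C_{k,q}\,n^{2k},\label{e:volmom}\\
\Piic(|B_n|\le n^2/\lambda)\le C\lambda^{-1/2},\qquad\Piic\big(\Reff(0,B_n^c)\le n/\lambda\big)\le C\lambda^{-1/2}.\label{e:lowtails}
\end{gather}
\end{lemma}

\begin{proof}
The sum in \eqref{e:volmom} is $\F_{n+1}$-measurable, so that bound follows from \eqref{e:compare} and Lemma \ref{l:balls}. By \eqref{e:compare} and Theorem \ref{t:known}, for $t>0$,
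\[
n\,\Piic(|B_n|\le t)\le\sum_{j=1}^n\E\big[|\partial B_j|\,;|B_j|\le t\big]\le\E[|\Cl|\wedge t]\le C\sqrt t.
\]
This is the first bound in \eqref{e:lowtails}.

For the second, let $k=\lceil n/2\rceil$. For $0\le j<k$, let $L_j$ be the number of open edges from $\partial B_j$ to $\partial B_{j+1}$ whose outer end is joined to $\partial B_{2k}$ by an open path avoiding $B_j$. By the Markov property, $\sum_j\E L_j\le\Gamma(k)\E V_k\le C$. These $k$ sets of edges are disjoint cutsets between $0$ and $\partial B_{2k}$. The Nash-Williams inequality gives
\[
\Reff(0,\partial B_{2k})\ge\sum_jL_j^{-1}\ge k^2\Big/\sum_jL_j.
\]
By Markov's inequality, $\P(\Reff(0,\partial B_{2k})\le n/\lambda)\le C/(\lambda n)$. Now use \eqref{e:sqrt} and $\Reff(0,B_n^c)\ge\Reff(0,\partial B_{2k})$.
\end{proof}

The IIC satisfies the mass-transport principle; see \cite{AL07} for background.

\begin{lemma}[Mass transport]\label{l:mtp}
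If $F(\omega,x,y)\ge0$ is invariant under simultaneous translation of its arguments, then
\[
\Eiic\sum_{x\in\Cl}F(\omega,0,x)=\Eiic\sum_{x\in\Cl}F(\omega,x,0).
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a path from $0$ to $x$. Translation by $-x$ maps the restriction of $\Q_p$ to $\{\zeta\text{ is open}\}$ to its restriction to $\{\zeta-x\text{ is open}\}$. This can be tested on cylinder events, so it also holds for $\Piic$. Partition $\{0\conn x\}$ according to the first open path in a fixed enumeration. It follows that translation by $-x$ maps $\Piic$ restricted to $\{0\conn x\}$ to $\Piic$ restricted to $\{0\conn-x\}$. Now sum over $x$.
\end{proof}

\section{Extrinsic distances: proof of Theorem \ref{t:arm}}\label{s:ext}

Fix $\eps$ and $\xi$ as in Theorem \ref{t:scale}. For $r\ge1$ put
\[
k_r=\min\{n:\xi(n)\ge r\},\qquad n_r=k_r\wedge\lceil r^{\alpha/2}\rceil,
\]
with $n_r=k_r$ for finite-range models. By Theorem \ref{t:scale}(a),
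\begin{equation}\label{e:kr}
k_{2r}\le Ck_r,\qquad c\,r^{1/(1/(2\wedge\alpha)+\eps)}\le k_r\le Cr^{1/(1/2-\eps)}\le Cr^3.
\end{equation}
We will show that $n_r$ is the intrinsic distance at which the IIC leaves $Q_r$.

\subsection{The cluster does not leave early}

\begin{prop}[An upper bound on the one-arm probability]\label{p:arm}
We have $\pi(r)\le C/n_r$.
\end{prop}

\begin{proof}
We may assume that $r$ is large. Let $n=n_r$ and $\sigma=\sigma_8(r)$. We bound $M=\max_{x\in B_n}|x|$ under $\P^r$ by a form of Kolmogorov's chaining.

Let $x_0,\dots,x_k$ be a geodesic from $0$ to $x\in B_n$, and put $x_i=0$ for $i<0$. For $m=1,2,4,\dots$, let $y_m$ be the average of $x_{k-i}$ over $m\le i<2m$. Then $y_1=x_{k-1}$, and $y_m=0$ for $m\ge n$. Thus
\[
|x|\le|x_k-x_{k-1}|+\sum_{m<n}|y_m-y_{2m}|,
\]
where $m$ runs over powers of $2$.

Call $(y,z)$ an \emph{$m$-pair} if $y\in B_n$, $d_\omega(y,z)\le4m$, and some geodesic from $0$ passes through $y$, then through $z$, and then continues for $m$ more steps. By Jensen's inequality,
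\[
|y_m-y_{2m}|^8\le\frac1{2m^2}\sum_{i=m}^{2m-1}\sum_{j=2m}^{4m-1}|x_{k-i}-x_{k-j}|^8\le Y_m,
\]
where
\[
Y_m=\frac1{m^2}\sum_{m\text{-pairs }(y,z)}\big(1+m\ind_{\{y=0\}}\big)|z-y|^8.
\]
Note that $Y_m$ does not depend on $x$. Apply the Markov property at the level of $z$, and then at the level of $y$. With Lemma \ref{l:balls} and Theorem \ref{t:scale}(c), this gives
\[
\E^rY_m\le\frac{\E|B_n|+m}{m^2}\,\Gamma(m)\,\E^r\sum_{z\in B_{4m}}|z|^8\le\frac{Cn}{m^2}\big(\xi(m)^8+m^{3/2}\sigma\big).
\]
In the same way, the maximum of $|x_k-x_{k-1}|^8$ over all these geodesics has mean at most $Cn\sigma$.

Since $n\le k_r$, Theorem \ref{t:scale}(a) gives $\xi(m)\le C(m/n)^{1/3}r$ for $m<n$. By Minkowski's inequality,
\[
(\E^rM^8)^{1/8}\le C(n\sigma)^{1/8}+C\sum_{m<n}\Big(n^{-1/8}(m/n)^{1/12}\,r+(n\sigma)^{1/8}m^{-1/16}\Big).
\]
Both series are geometric, so $\P^r(M>r)\le C/n+Cn\sigma r^{-8}$.

If $0\conn Q_r^c$, then one of three things happens: $\partial B_n\ne\emptyset$; or the ball of radius $n$ formed with edges of length at most $r$ leaves $Q_r$; or a longer open edge touches that ball. Hence
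\[
\pi(r)\le\frac Cn+Cn\sum_xD(x)\big((|x|/r)^8\wedge1\big)\le\frac Cn+Cnr^{-(\alpha\wedge7)}.
\]
By \eqref{e:kr}, $n^2\le Cr^{\alpha\wedge6}$. This completes the proof.
\end{proof}

\subsection{The cluster does not leave late}
Let $\Delta_r=d_\omega(0,Q_r^c)$. For $S\subset Q_r$ and $y\in Q_r\setminus S$, consider critical percolation with the vertices of $S$ deleted, and put
\[
z_j(y,S)=\E\big[|\partial B_j(y)|\,;\,B_j(y)\subseteq Q_r\big],\qquad\Phi(r)=\max_{y,S}\sum_{j\ge0}z_j(y,S).
\]
Clearly
\begin{equation}\label{e:PhiG}
1\le\Phi(r)\le\sum_{x\in Q_{2r}}G(x).
\end{equation}

\begin{prop}[The distance to the complement of a ball]\label{p:late}
For all $r\ge1$ and $j\ge0$,
\[
\Phi(r)\le Cn_r\qquad\text{and}\qquad\Piic(\Delta_r>j)\le Ce^{-j/\Phi(r)}.
\]
\end{prop}

\begin{proof}
Write $z_j=z_j(y,S)$ and $\Phi=\Phi(r)$. The Markov property at level $i$ gives
\begin{equation}\label{e:zrec}
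\sum_{j\ge i}z_j\le\Phi z_i.
\end{equation}
So each tail sum is at most $1-1/\Phi$ times the previous one, and $\sum_{j\ge i}z_j\le\Phi e^{-i/\Phi}$. By \eqref{e:compare}, $\Piic(\Delta_r>j)\le z_j(0,\emptyset)$. The left-hand side is non-increasing in $j$. Summing over $\lceil\Phi\rceil$ consecutive values of $j$ therefore proves the second claim.

By \eqref{e:zrec}, $\sum_jz_j\le\sum_{j<i}z_j+\Phi z_i$. Average over $1\le i\le k$ and maximize over $y$ and $S$ to get
\[
\Phi\le\E|B_k|+\frac{\Phi}{k}\,\E|B_k\cap Q_{2r}|.
\]
For $k=\lceil Ck_{2r}\rceil$, Theorem \ref{t:scale}(b) bounds the last term by $\Phi/6$. Thus $\Phi\le Ck_r$.

It remains to show that $\Phi\le Cr^{\alpha/2}$ in a long-range model. Explore the cluster of $y$ breadth-first, revealing the edges at one vertex in each step. Stop when the cluster is exhausted or when an open edge to $Q_r^c$ has been found. Let $M$ be the number of steps. Every ball $B_j(y)$ that is contained in $Q_r$ has then been discovered. Each step discovers at most $p_c$ vertices in conditional expectation, so $\sum_jz_j\le1+p_c\E M$.

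Each vertex of $Q_r$ has an open edge to $Q_r^c$ with probability at least $cr^{-\alpha}$. These events are independent of each other and of the edges inside $Q_r$. By Theorem \ref{t:known},
\[
\E M\le\sum_{i\ge1}(1-cr^{-\alpha})^{i-1}\,\P(|\Cl|\ge i)\le Cr^{\alpha/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:arm}]
Let $n=\lceil C\Phi(r)\rceil$ with $C$ large. By Proposition \ref{p:late} and \eqref{e:sqrt},
\[
\tfrac12\le\Piic(\Delta_r\le n)\le C\sqrt{n\pi(r)}.
\]
Together with Propositions \ref{p:arm} and \ref{p:late}, this shows that
\begin{equation}\label{e:equiv}
1/\pi(r)\asymp\Phi(r)\asymp n_r.
\end{equation}
This holds for every $\eps$, with constants that depend on $\eps$.

If $\alpha<4$, then $\alpha/2<2\wedge\alpha$. So for small $\eps$, \eqref{e:kr} gives $n_r\asymp r^{\alpha/2}$, which proves (a). If $\alpha\ge4$, then letting $\eps\to0$ in \eqref{e:kr} proves (b).

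Now assume \eqref{e:H}. Its second bound implies that $\sum_{x\in Q_r}G(x)\le Cr^2$. So $\pi(r)\ge cr^{-2}$ by \eqref{e:PhiG} and \eqref{e:equiv}. For the other direction, counting the vertices of a geodesic and using the BK-inequality gives $\P(k<d_\omega(0,x)<\infty)\le(G*G)(x)/k$. Therefore
\[
\E|B_k\cap Q_r|\ge cr^2-Cr^4/k.
\]
Take $k=\lceil Kr^2\rceil$ with $K$ large, and then $\eps$ so small that the right-hand side exceeds $\eps k$ for all $r\ge1$. Theorem \ref{t:scale}(b), with $n=k_r$, forces $k<Ck_r$. Thus $n_r\ge cr^2$, and (c) follows from \eqref{e:equiv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dim}]
Suppose that a finite-range model satisfies the triangle condition. By \eqref{e:PhiG}, \eqref{e:equiv} and Theorem \ref{t:arm}(b), $\sum_{x\in Q_{2r}}G(x)\ge r^{2-o(1)}$. Then \eqref{e:dthird} gives $d\ge6$.
\end{proof}

\section{Exit times: proof of Theorem \ref{t:exit} and Theorem 0}\label{s:walk}

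\subsection{The upper bound}
The usual bound on the exit time is $\Reff(0,Q_r^c)$ times the volume of the component of $0$ in $Q_r$. It is too weak when $\alpha<4$, because the walk leaves along a long edge before it has seen most of that component. We use instead a form of Thomson's principle, which involves only the volume of intrinsic balls.

\begin{lemma}[Exit times averaged over the starting point]\label{l:thomson}
Let $S$ be a finite set of vertices in an infinite, connected, locally finite graph. Let $d_x$ be the graph distance from $x$ to $S^c$. Then
\[
\sum_{x\in S}\mu_x\,E^x\tau_S\le2\sum_{x\in S}\mu_x\,d_x\,V_{2d_x}(x).
\]
\end{lemma}

\begin{proof}
Let $\varphi(x)=E^x\tau_S$, and let $T$ be the left-hand side. The function $\varphi$ vanishes outside $S$, and $\sum_{y\sim x}(\varphi(x)-\varphi(y))=\mu_x$ for $x\in S$. Hence $T=\sum_e|\nabla\varphi(e)|^2$.

Choose a geodesic $\zeta_x$ from each $x\in S$ to $S^c$, and put $w_e=\sum_{x:\,e\in\zeta_x}\mu_x$. Then
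\[
T\le\sum_{x\in S}\mu_x\sum_{e\in\zeta_x}|\nabla\varphi(e)|=\sum_ew_e|\nabla\varphi(e)|\le T^{1/2}\Big(\sum_ew_e^2\Big)^{1/2}.
\]
So $T\le\sum_{x,y\in S}\mu_x\mu_y|\zeta_x\cap\zeta_y|$, where we count common edges. At the cost of a factor $2$, restrict the sum to $d_y\le d_x$. For such a pair, $|\zeta_x\cap\zeta_y|$ is at most $d_x$, and it vanishes unless $y\in B_{2d_x}(x)$.
\end{proof}

\begin{prop}[An upper bound on the mean exit time]\label{p:exitup}
We have $\Es\tau_{Q_r}\le C\pi(r)^{-3}$.
\end{prop}

\begin{proof}
For $x\in\Cl$ put $\Delta(x)=d_\omega(x,Q_{4r}(x)^c)$ and
\[
f(x)=\mu_xE^x_\omega\tau_{Q_r(x)},\qquad h(x)=2\mu_x\Delta(x)V_{2\Delta(x)}(x).
\]
Let $S_z=\Cl\cap Q_{2r}(z)$. Lemma \ref{l:thomson}, applied to $S_z$, gives
\[
\sum_{x\in\Cl\cap Q_r(z)}f(x)\le\sum_{x\in S_z}h(x).
\]
Divide by $|S_z|$, sum over those $z$ for which $0\in S_z$, and take expectations. By Lemma \ref{l:mtp}, the left-hand side becomes
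\[
\Eiic\sum_{x\in\Cl}\sum_z\frac{\ind_{\{0\in S_z,\,x\in Q_r(z)\}}}{|S_z|}f(x)
=\Eiic\sum_{x\in\Cl}\sum_z\frac{\ind_{\{x\in S_z,\,0\in Q_r(z)\}}}{|S_z|}f(0)=|Q_r|\,\Eiic f(0).
\]
In the same way, the right-hand side becomes $|Q_{2r}|\,\Eiic h(0)$. Since $\mu_0\ge1$, we obtain $\Es\tau_{Q_r}\le C\,\Eiic h(0)$.

Let $n=\lceil\Phi(4r)\rceil$. By H\"older's inequality, \eqref{e:volmom} and Proposition \ref{p:late},
\[
\Eiic h(0)\le\sum_{k\ge1}2kn\,\Eiic\big[\mu_0V_{2kn}\,;\,\Delta_{4r}>(k-1)n\big]\le C\sum_{k\ge1}(kn)^3e^{-k/3}\le Cn^3.
\]
Finally, $n\le Cn_{4r}\le Cn_r\le C/\pi(r)$ by \eqref{e:kr} and \eqref{e:equiv}.
\end{proof}

\subsection{The lower bound}

\begin{prop}[A lower bound on the exit time]\label{p:exitlow}
For all $r,\lambda\ge1$,
\[
\Ps\big(\pi(r)^3\tau_{Q_r}<1/\lambda\big)\le C\lambda^{-1/28}.
\]
\end{prop}

\begin{proof}
We first treat intrinsic balls. Let $\mathcal R=\Reff(0,B_n^c)$, let $k\le\mathcal R/2$ be a positive integer, and let $y\in B_k$. We use two standard facts about networks; see \cite[Chapter 2]{LP16}. The walk leaves $B_n$ before it hits $y$ with probability at most $\Reff(0,y)/\mathcal R\le k/\mathcal R$. From $y$, it leaves $B_n$ before it returns to $y$ with probability $1/(\mu_y\Reff(y,B_n^c))\le2/\mathcal R$.

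So the probability that $y$ is visited fewer than $k$ times before $\tau_{B_n}$ is at most $3k/\mathcal R$. Markov's inequality for the number of such $y$ gives
\[
P^0_\omega\big(\tau_{B_n}<k|B_k|/2\big)\le6k/\mathcal R.
\]
This bound is trivially true when $k>\mathcal R/2$.

Let $\delta\in(0,1)$ and $k=\lceil\delta n\rceil$. By \eqref{e:lowtails}, we have $\mathcal R\ge\delta^{1/2}n$ and $|B_k|\ge2\delta k^2$ outside an event of probability at most $C\delta^{1/4}$. If $\delta n\ge1$, it follows that
\[
\Ps(\tau_{B_n}<\delta^4n^3)\le C\delta^{1/4}.
\]
If $\delta n<1$ this is trivial, since exit times are at least $1$.

Now take $n=\lfloor\delta/\pi(r)\rfloor$, and suppose that $n\ge1$. By \eqref{e:sqrt}, $\Piic(B_n\not\subseteq Q_r)\le C\sqrt\delta$. If $B_n\subseteq Q_r$, then $\tau_{Q_r}\ge\tau_{B_n}$. Hence
\[
\Ps\big(\pi(r)^3\tau_{Q_r}<\delta^7/8\big)\le C\delta^{1/4}.
\]
If $n=0$, this event is empty. The proposition follows on setting $\delta^7=8/\lambda$, as we may assume that $\lambda>8$.
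\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{t:exit}]
Propositions \ref{p:exitup} and \ref{p:exitlow} give $\Es\tau_{Q_r}\asymp\pi(r)^{-3}$. The upper tails of $\tau_{Q_r}$ and of $E^0_\omega\tau_{Q_r}$ follow from Markov's inequality. The lower tail of $\tau_{Q_r}$ is Proposition \ref{p:exitlow}. If $E^0_\omega\tau_{Q_r}<t$, then $P^0_\omega(\tau_{Q_r}<2t)\ge\frac12$. So
\[
\Piic(E^0_\omega\tau_{Q_r}<t)\le2\,\Ps(\tau_{Q_r}<2t),
\]
which gives the remaining lower tail.
\end{proof}

\begin{proof}[Proof of Theorem 0]
Apply Theorem \ref{t:exit} with $r=2^i$ and $\lambda=r^\delta$, for arbitrary $\delta>0$. Exit times are monotone in $r$. So the Borel--Cantelli lemma and Theorem \ref{t:arm} give \eqref{e:ext0}.

By Lemma \ref{l:good}, for all $n,\lambda\ge1$ the event
\[
\big\{n^2/\lambda\le V_n\le\lambda n^2,\ \Reff(0,B_n^c)\ge n/\lambda\big\}
\]
has $\Piic$-probability at least $1-C\lambda^{-1/2}$. For a random infinite, connected, locally finite rooted graph, such a polynomial bound implies the three limits in \eqref{e:int0}, with $\sum_{x\in W_n}\mu_x$ in place of $|W_n|$. This is \cite[Theorem 1.5]{KM08}; see also \cite{BJKS}.

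Finally, apply \eqref{e:volmom} with $k=1$ and $q$ large. The Borel--Cantelli lemma gives $\max_{x\in B_n}\mu_x=n^{o(1)}$ almost surely. Since $W_n\subseteq B_n$, the limit for $|W_n|$ follows.
\end{proof}

\end{document}
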